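\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calI}{\mathcal I}
\newcommand{\dist}{\operatorname{dist}}

\title[Zero sets of Carleman classes]{Zero Sets of Analytic Carleman Classes: A Packing Criterion and Derivatives of Blaschke Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30D60, 30C15; Secondary 30H10, 30J10}
\keywords{Carleman class, Gevrey class, zero set, Blaschke product, Beurling--Carleson set}

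\begin{document}
\begin{abstract}
We describe the zero sets of every analytic Carleman class in the unit disk. A sequence in the closed disk is a zero set if and only if the places where it is dense can be covered by nested arcs that obey a quadratic packing condition. The defining sequence of the class is only assumed to be logarithmically convex. For Gevrey classes the criterion takes a simple analytic form. If $0<s<\frac12$, a Blaschke sequence is the zero sequence of a function with Taylor coefficients $O(e^{-cm^s})$, for some $c>0$, if and only if every Blaschke product obtained by sliding its points toward the origin has derivative in $H^s$. The proofs combine a telescoping kernel estimate, a rational model, and a $\bar\partial$ argument that removes the poles of the model.
\end{abstract}
\maketitle

\section{Introduction}

Let $M=(M_n)_{n\ge0}$ be a logarithmically convex sequence of positive numbers with $M_0=1$ and $M_n^{1/n}\to\infty$. The analytic Carleman class $A\{M\}$ consists of the holomorphic functions in $\D$ for which
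\[
\sup_\D|f^{(n)}|\le C^{n+1}M_n\qquad(n\ge0)
\]
with some $C=C(f)$. Let $Z$ be a sequence in $\overline\D$, in which a point may be repeated finitely or infinitely often. We call $Z$ a \emph{zero set} for $A\{M\}$ if some $f\not\equiv0$ in the class vanishes at each point of $Z$ at least to the order with which that point occurs. In this paper we determine these sequences for every $M$.

The problem goes back to Beurling and Carleson \cite{Beu40,Car52}. For H\"older classes and for $A^\infty$, the zero sets in $\D$ are described by the Blaschke condition and the integrability of $\log\dist(\cdot,Z)$ on $\T$; see \cite{TW71,Nel71}. For Carleman classes, Salinas and Korenblum \cite{Sal55,Kor65} decided when a single boundary zero of infinite order is possible. For the Gevrey classes $M_n=n!^{1/s}$, $0<s<\frac12$, Carleson showed that the complementary arcs of a set of such zeros satisfy
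\begin{equation}\label{eq:theta}
\sum_J|J|^\theta<\infty,\qquad\theta=\frac{1-2s}{1-s}.
\end{equation}
Sufficient conditions were given in \cite{KP74}. Hru\v s\v c\"ev \cite{Hru77} then described these boundary sets completely and showed that \eqref{eq:theta} is not sufficient. Zeros inside the disk are the ones that represent eigenvalues of non-selfadjoint operators. The known results control their limit set \cite{EG05} or, in quasianalytic classes, their number \cite{BFV,Sod19}. We know of no earlier description of the zero sequences themselves, even for Gevrey classes.

The exponent $\theta$ is also critical for derivatives of inner functions. Ivrii and Nicolau \cite{IN24} proved that $S_\mu'\in H^s$ whenever $\mu$ is supported on a null set satisfying \eqref{eq:theta} with a smaller exponent, and that this fails at $\theta$. Fang and He \cite{FH26} showed that at $\theta$ it can fail for all nonzero submeasures of $\mu$ at once. So in both problems the Beurling--Carleson sum stops short of the answer at the same exponent. We shall see that the Gevrey zero problem is in fact a problem about $H^s$ derivatives.

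We begin with the general criterion. Put
\[
T(r)=\sup_{n\ge0}\frac{r^n}{M_n},
\]
and define $N_k$ by $T(N_k)=e^k$ for $k\ge1$. In the Gevrey case $N_k\asymp k^{1/s}$. We measure the density of $Z$ near $\zeta\in\T$ at scale $y>0$ by
\[
n_Z(\zeta,y)=\#\{a\in Z:|a-\zeta|\le y\}+y\sum_{a\in Z,\ |a-\zeta|>y}\frac{1-|a|}{|a-\zeta|^2}.
\]

\begin{theorem}\label{thm:main}
A sequence $Z\subset\overline\D$ is a zero set for $A\{M\}$ if and only if there are $Q\ge1$ and sets $\T\supset G_1\supset G_2\supset\cdots$ such that, with $y_k=k/(QN_k)$, the following hold for every $k$.
\begin{enumerate}
\item[(a)] $G_k$ contains every $\zeta\in\T$ with $n_Z(\zeta,y_k)\ge k$.
\item[(b)] $G_k$ is a finite, possibly empty, union of disjoint closed arcs of length at least $y_k$.
\item[(c)] Each of these arcs $J$ satisfies
\[
\sum_{l\ge k}|G_l\cap J|\le QN_k|J|^2 .
\]
\end{enumerate}
If $Z\subset\D$ is a zero set, the function may be chosen so that its inner factor is exactly the Blaschke product with zeros $Z$.
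\end{theorem}

The whole circle counts as an arc. No regularity of $M$ is required. Since boundary points may be repeated infinitely often, the theorem also covers boundary sets of uniqueness.

We next give a criterion with no auxiliary sets. It holds when
\begin{equation}\label{eq:regular}
\log T(tr)\le Ct^\sigma\bigl(1+\log T(r)\bigr)\qquad(t\ge1,\ r>0)
\end{equation}
for some $C$ and some $0<\sigma<1$. Examples are the Gevrey sequences, for which $\log T(r)\asymp r^s$ at infinity, and $M_n=e^{n^2}$.

\begin{theorem}\label{thm:blaschke}
Assume \eqref{eq:regular}. A Blaschke sequence $Z=(a_j)\subset\D$ is a zero set for $A\{M\}$ if and only if
\begin{equation}\label{eq:Bcond}
\int_\T\log T(|B'(\zeta)|)\,|d\zeta|<\infty
\end{equation}
for every Blaschke product $B$ whose zeros have the form $r_ja_j$ with $0\le r_j\le1$.
\end{theorem}

Here $|B'|$ is the angular derivative \eqref{eq:angular}. By Ahern and Clark \cite{AC74}, $B'\in H^s$ exactly when this function is in $L^s(\T)$. This gives the Gevrey case.

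\begin{corollary}
Let $0<s<\frac12$. A Blaschke sequence $(a_j)$ is the zero sequence in $\D$ of a function with Taylor coefficients $O(e^{-cm^s})$, for some $c>0$, if and only if $B'\in H^s$ for every Blaschke product $B$ with zeros $r_ja_j$, $0\le r_j\le1$.
\end{corollary}

\subsection*{Ideas of the proofs and organization}
At level $k$, a function in $A\{M\}$ behaves like a polynomial of degree $N_k$ up to an error $e^{-k}$. Hence smallness at depth $k/N_k$ forces smallness on the circle, and the level sets of $|f|$ satisfy (c). A self-reproducing effect of this kind also underlies Hru\v s\v c\"ev's criterion. A telescoping argument turns (c) into a sublinear estimate for the kernel $|\zeta-z|^{-2}$.

For the converse we build a rational function with the prescribed zeros. Its poles are placed by a regularization with power tails. That idea comes from Nazarov's lemma in the proof \cite{MNH06} of the Beurling--Malliavin theorem \cite{BM62}. Further factors make the function small wherever the poles of later levels are felt, and the kernel estimate bounds their total cost. For irregular $M$ the poles of one level can be too close to the circle for the next level. We therefore remove them, level by level, with polynomial multipliers.

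Section~\ref{sec:prelim} collects elementary facts. Sections~\ref{sec:nec}--\ref{sec:poles} prove Theorem~\ref{thm:main}, and Section~\ref{sec:blaschke} proves Theorem~\ref{thm:blaschke}.

\subsection*{Notation and conventions}
Lengths on $\T$ are not normalized, and distances are Euclidean. We put $I(\zeta,r)=\{\xi\in\T:|\xi-\zeta|\le r\}$. A point $a\in\overline\D$ is written $a=(1-d_a)x_a$ with $x_a\in\T$ and $d_a=1-|a|$, where $x_0=1$. Sums over sequences count multiplicity. We use $\|\cdot\|$ for the supremum norm on $\T$ and for the mass of a positive measure, and $\delta_x$ for a unit point mass. The relations $\lesssim$, $\gtrsim$ and $\asymp$ hold up to constants that do not depend on the level. Both theorems are trivial for finite $Z$, so $Z$ is infinite from now on.

\section{Preliminaries}\label{sec:prelim}

We have $T(er)\ge eT(r)$ when $T(r)>1$, and $T$ grows faster than every power. Therefore
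\begin{equation}\label{eq:Nk}
N_k<N_{k+1}\le eN_k,\qquad N_k\to\infty,\qquad\log N_k=o(k).
\end{equation}
Each point of $Z$ contributes to $n_Z(\zeta,y)$ a term in $[0,1]$ that is nondecreasing in $y$. In particular (a)--(c) remain true if $Q$ is increased.

For $b\in\D$ let $\beta_b(z)=(|b|-\bar x_bz)/(1-\bar bz)$. Then
\begin{equation}\label{eq:factor}
1-|\beta_b(z)|^2=\frac{(1-|z|^2)(1-|b|^2)}{|1-\bar bz|^2},\qquad|\zeta-x_b|\le2|\zeta-b|\quad(\zeta\in\T).
\end{equation}
For a Blaschke product $B=\prod\beta_b$ we have
\begin{equation}\label{eq:angular}
|B'(\zeta)|=\sum_b\frac{1-|b|^2}{|\zeta-b|^2},\qquad\zeta\in\T.
\end{equation}
If $|z|\le3$ and $|1-\bar bz|\ge c|\zeta-b|$ for all zeros $b$, then \eqref{eq:factor} gives
\begin{equation}\label{eq:outside}
\sum_b\log^+|\beta_b(z)|\le4c^{-2}(|z|-1)_+|B'(\zeta)|.
\end{equation}

\begin{lemma}\label{lem:coeff}
Suppose that $f=\sum_{m\ge0}\hat f(m)z^m$ satisfies $|\hat f(m)|\le C\,T(m/C)^{-2}$. If $P$ is a polynomial and $U$ is an inner function dividing $Pf$, then $Pf/U\in A\{M\}$.
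\end{lemma}

\begin{proof}
The function $Pf$ satisfies a bound of the same form, so we may take $P=1$. Then
\[
|\widehat{f/U}(m)|=|\langle f,z^mU\rangle|\le\Bigl(\sum_{l\ge m}|\hat f(l)|^2\Bigr)^{1/2}\lesssim T(m/C)^{-3/2}.
\]
Now use $m^n\le C^nM_nT(m/C)$ and $\sum_mT(m/C)^{-1/2}<\infty$.
\end{proof}

\section{Necessity of the packing condition}\label{sec:nec}

Let $f\not\equiv0$ vanish on $Z$. We normalize so that $\|f^{(n)}\|\le Q_0^nM_n$ for all $n\ge0$, where $Q_0\ge1$. Then $u=-\log|f|$ is nonnegative and integrable on $\T$.

Given $k$, let $n=n(k)$ be an index with $M_n=N_k^ne^{-k}$. Logarithmic convexity gives $M_i\le N_k^i$ for $i\le n$. By the Hermite--Genocchi formula for divided differences, any $i$ terms $a_1,\dots,a_i$ of $Z$ satisfy
\begin{equation}\label{eq:hermite}
|f(z)|\le\frac{Q_0^iM_i}{i!}\prod_{j=1}^i|z-a_j|,\qquad z\in\overline\D.
\end{equation}
The sequence $Z$ has a cluster point $\zeta_0\in\T$. Taking $i=n$ and letting the $a_j$ tend to $\zeta_0$, we get $u(\zeta)\ge k-Q_0N_k|\zeta-\zeta_0|$. Since $u$ is finite at points arbitrarily close to $\zeta_0$, it follows that
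\[
\eta_k:=\frac{k}{30Q_0N_k}\longrightarrow0 .
\]
Let $D_k(\zeta)$ be the closed disk with center $(1-\eta_k)\zeta$ and radius $\eta_k/2$.

\begin{lemma}\label{lem:small}
For large $k$ we have $u(\zeta)>k/4$ in each of the following cases:
\begin{enumerate}
\item[(i)] at least $k/2$ terms of $Z$ lie within $2\eta_k$ of $\zeta$;
\item[(ii)] $|f|\le e^{-k}$ on $D_k(\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use \eqref{eq:hermite} with $i=\min\{n,\lceil k/2\rceil\}$. If $i=n$, then $|f(\zeta)|\le e^{-k}(k/15)^n/n!\le e^{-14k/15}$. Otherwise $|f(\zeta)|\le(k/15)^i/i!\le(2e/15)^i\le e^{-k/2}$.

(ii) Let $P$ be the Taylor polynomial of $f$ at $\zeta$ of degree $n-1$. For $|z-\zeta|\le3\eta_k$ we have $|P(z)|\le e^{k/10}$. If also $z\in\overline\D$, then $|f(z)-P(z)|\le e^{-9k/10}$. Thus $|P|\le2e^{-9k/10}$ on $D_k(\zeta)$. Apply the three circles theorem with center $(1-\eta_k)\zeta$ and radii $\eta_k/2$, $\eta_k$, $2\eta_k$. It gives $|f(\zeta)|=|P(\zeta)|\le\sqrt2\,e^{-2k/5}$.
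\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{thm:main}]
Take $Q=3000Q_0$ for the moment, and call $\xi\in\T$ \emph{$k$-dense} if $n_Z(\xi,y_k)\ge k$. Let $U_k$ be the open set $\{u>k/4\}$. We claim that, for large $k$,
\begin{equation}\label{eq:dense}
I(\xi,\eta_k)\subset U_k\quad\text{for every $k$-dense point }\xi.
\end{equation}
If at least $k/2$ terms of $Z$ lie within $\eta_k$ of $\xi$, this is Lemma~\ref{lem:small}(i). Otherwise
\[
\sum_{|a-\xi|>\eta_k}\frac{d_a}{|a-\xi|^2}\ge\frac k{2y_k}.
\]
Let $\zeta\in I(\xi,\eta_k)$ and $z\in D_k(\zeta)$. Then $1-|z|\ge\eta_k/2$, and $|1-\bar az|\le\frac72|a-\xi|$ for the points in this sum. By \eqref{eq:factor},
\[
-\log|f(z)|\ge\frac12\sum_{a\in Z\cap\D}\bigl(1-|\beta_a(z)|^2\bigr)\ge\frac{\eta_k}{49}\cdot\frac k{2y_k}\ge k.
\]
So Lemma~\ref{lem:small}(ii) applies, and \eqref{eq:dense} follows.

For large $k$, let $G_k$ be the closure of the union of those components of $U_k$ that contain an $l$-dense point for some $l\ge k$. Each such component has length at least $\eta_k$. Indeed, if $y_l\ge y_k$, we apply \eqref{eq:dense} at level $l$. If $y_l<y_k$, then an $l$-dense point is also $k$-dense. The sets $G_k$ therefore decrease and satisfy (a) and (b). They differ from subsets of $U_k$ by finitely many points, so $G_k\ne\T$ for large $k$.

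Let $J$ be an arc of $G_k$, and let $\zeta$ be one of its endpoints. Then $\zeta\notin U_k$, so $|f(z)|>e^{-k}$ at some $z\in D_k(\zeta)$. The Poisson integral of $u$ at $z$ is at most $-\log|f(z)|<k$. On $J$ the Poisson kernel at $z$ is $\gtrsim\eta_k/|J|^2$. Hence
\[
\sum_{l\ge k}|G_l\cap J|\le4\int_Ju\,|d\xi|\lesssim\frac k{\eta_k}|J|^2\lesssim N_k|J|^2 .
\]
It remains to put $G_k=\T$ for the finitely many other $k$ and to increase $Q$.
\end{proof}

\section{A kernel estimate}\label{sec:kernel}

For a finite positive measure $\nu$ on $\T$ and $N>0$, set
\[
K_\nu(\zeta)=\int_\T\frac{d\nu(t)}{|\zeta-t|^2},\qquad\calE(\nu,N)=\int_\T\min\Bigl\{1,\frac{K_\nu(\zeta)}N\Bigr\}\,|d\zeta| .
\]

\begin{lemma}\label{lem:kernel}
Assume \textup{(b)} and \textup{(c)}. Then $\sum_k|G_k|<\infty$. If $\nu_1\ge\nu_2\ge\cdots$ are finite positive measures and $\nu_k$ is carried by $G_k$, then
\[
\sum_k\calE(\nu_k,N_k)\le C\bigl(1+\|\nu_1\|\bigr)^{1/2}.
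\]
\end{lemma}

\begin{proof}
The first assertion is (c) with $k=1$. For an arc $J$ of $G_k$ put $m_J=\sum_{l\ge k}|G_l\cap J|$, and let
\[
S_k=\sum_J\sqrt{\nu_k(J)\,m_J},
\]
the sum being over the arcs of $G_k$. The arcs $J'$ of $G_{k+1}$ inside $J$ satisfy $\sum m_{J'}=m_J-|J|$ and $\sum\nu_{k+1}(J')\le\nu_k(J)$. By the Cauchy--Schwarz inequality and (c),
\[
S_{k+1}\le\sum_J\sqrt{\nu_k(J)(m_J-|J|)}\le S_k-\sum_J\frac{|J|}2\sqrt{\frac{\nu_k(J)}{m_J}}\le S_k-\frac12\sum_J\sqrt{\frac{\nu_k(J)}{QN_k}} .
\]
Also $S_1\le(\|\nu_1\|\sum_k|G_k|)^{1/2}$. Finally,
\begin{equation}\label{eq:onearc}
\calE(\nu_k,N_k)\le\sum_J\int_\T\min\Bigl\{1,\frac{\nu_k(J)}{N_k\dist(\zeta,J)^2}\Bigr\}|d\zeta|\lesssim|G_k|+\sum_J\sqrt{\frac{\nu_k(J)}{N_k}} .
\end{equation}
Summing over $k$ proves the lemma.
\end{proof}

We call a decreasing sequence $(G_k)$ \emph{admissible} for $Z$ if it satisfies (a) and (b), if $\sum_k|G_k|<\infty$, and if there are $C$ and $\sigma<1$ such that
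\begin{equation}\label{eq:adm}
\sum_k\calE(\nu_k,N_k)\le C\bigl(1+\|\nu_1\|\bigr)^\sigma
\end{equation}
for every finite chain $\nu_1\ge\dots\ge\nu_n$ of finitely supported positive measures with $\nu_k$ carried by $G_k$. By Lemma~\ref{lem:kernel}, the rest of Theorem~\ref{thm:main} follows from the next statement, which is proved in Sections~\ref{sec:model} and~\ref{sec:poles}.

\begin{proposition}\label{prop:suff}
If there is an admissible sequence for $Z$, then $Z$ is a zero set for $A\{M\}$. When $Z\subset\D$, the inner factor of the function can be taken to be the Blaschke product with zeros $Z$.
\end{proposition}

\section{A rational model}\label{sec:model}

Let $(G_k)$ be admissible. Some $G_k$ is not the whole circle, so (a) gives $\sum_{a\in Z}d_a<\infty$. Thus $Z$ has a cluster point on $\T$, and this point lies in every $G_k$. In particular $y_k\le|G_k|\to0$.

Fix a large $k_0$, such that $y_k\le\frac13$ for $k\ge k_0$. Let $k_{i+1}$ be the least integer $k\ge2k_i$ with $N_k\ge4N_{k_i}$, and write
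\[
L_i=N_{k_i},\qquad Y_i=y_{k_i}=\frac{k_i}{QL_i},\qquad\Gamma_i=G_{k_i}.
\]
By \eqref{eq:Nk}, for each $i$,
\begin{equation}\label{eq:dichotomy}
k_{i+1}=2k_i\quad\text{or}\quad L_{i+1}\le4eL_i.
\end{equation}
Hence $\log L_{i+1}=o(k_i)$. We also have $\sum_ik_i|\Gamma_i|\le2\sum_k|G_k|$.

Only finitely many terms $a\in Z$ have $d_a>\frac12$ or $I(x_a,d_a)\not\subset\Gamma_0$. Otherwise there would be points outside $\Gamma_0$ arbitrarily close to a cluster point of $Z$, contrary to (a). We set these terms aside. Let $Z'$ be a finite subsequence of the remaining ones, and take any $p\ge1$ with $k_p>\#Z'$. \emph{All constants below are independent of $Z'$ and $p$.}

Split $Z'$ into blocks $Z_1,\dots,Z_p$. A point $a$ goes into $Z_i$ if $i$ is the first index with $I(x_a,d_a)\not\subset\Gamma_i$. It goes into $Z_p$ if there is no such index below $p$. Put $Z_0=\varnothing$. For each $a\in Z_i$ we have $x_a\in\Gamma_{i-1}$, and there is $\zeta_a\in\T$ with
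\begin{equation}\label{eq:witness}
|\zeta_a-a|\le2d_a,\qquad n_{Z_i}(\zeta_a,Y_i)<k_i .
\end{equation}
This follows from (a) when $i<p$, and from $\#Z'<k_p$ when $i=p$.

\begin{lemma}\label{lem:push}
If $k_0$ is large enough, there are depths $h_a\in[d_a,\frac12]$, $h_a>0$, such that the points $b_a=(1-h_a)x_a$ satisfy
\[
\sum_{a\in Z'}h_a\le C,\qquad\sum_{a\in Z_i}\frac{h_a}{|\zeta-b_a|^2}\le CL_i\quad(\zeta\in\T,\ 1\le i\le p).
\]
\end{lemma}

\begin{proof}
Fix a nonempty block $Z_i$, and write $Y=Y_i$ and $\Lambda=QL_i=k_i/Y$.

\emph{Step 1: counting.} For an arc $I$ let $n_I$ be the number of $a\in Z_i$ with $x_a\in I$ and $d_a\le|I|$. We claim that
\begin{equation}\label{eq:count}
n_I\le C_1\Lambda(|I|+Y)
\end{equation}
with an absolute constant $C_1\ge1$. For $\zeta\in\T$ let $\zeta^*$ be a nearest point of $\{\zeta_a:a\in Z_i\}$. Put $r_a=\max\{d_a,Y/4\}$. If $\zeta\in I(\zeta_a,r_a)$, then $|\zeta^*-a|\le4r_a$, and so $a$ contributes at least $Y/(16r_a)$ to $n_{Z_i}(\zeta^*,Y)$. For the points counted by $n_I$, the arcs $I(\zeta_a,r_a)$ lie in one arc of length $\lesssim|I|+Y$. Integrating $n_{Z_i}(\zeta^*,Y)<k_i$ over that arc gives $n_IY\lesssim k_i(|I|+Y)$, which is \eqref{eq:count}.

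\emph{Step 2: heavy arcs.} Call a half-open dyadic arc $I$ heavy if
\[
\sum_{a\in Z_i,\ x_a\in I}\max\{d_a,|I|\}>6C_1\Lambda|I|^2 .
\]
The whole circle is not heavy, by \eqref{eq:count}, and every $x_a$ lies in a heavy arc. Let $\calI_i$ be the finite family of maximal heavy arcs. We show that
\begin{equation}\label{eq:cost}
\sum_iQL_i\sum_{I\in\calI_i}|I|^2\le C,
\end{equation}
where $C$ does not depend on $k_0$ either.

The arcs with $\sum_{a\in Z_i,\,x_a\in I}d_a>3C_1\Lambda|I|^2$ contribute at most $\sum_{a\in Z}d_a$ in total. Every other heavy arc has $n_I>3C_1\Lambda|I|$, so $|I|<Y/2$ by \eqref{eq:count}. For such an arc put $k=\lceil2\Lambda|I|\rceil$. Then $k\le k_i$, $n_I\ge k$, and $y_k\ge k/\Lambda\ge2|I|$. The points counted by $n_I$ lie within $2|I|$ of every point of $I$. Hence $I\subset G_k$ by (a).

Let $v=\sum_l\mathbf 1_{G_l}$, which is integrable. The arcs with $k\ge k_{i-1}$ lie in $\Gamma_{i-1}$, and $\Lambda|I|\le\min\{v,k_i\}$ on them. Their total contribution is at most
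\[
\sum_i\int_{\Gamma_{i-1}}\min\{v,k_i\}\,|d\zeta|\le3\int_\T v\,|d\zeta|,
\]
because $v\ge k_{i-1}$ on $\Gamma_{i-1}$ and $k_i\ge2k_{i-1}$. The arcs with $k<k_{i-1}$ have length at most $Y_{i-1}$ and meet $\Gamma_{i-1}$. By (b), their total length is at most $3|\Gamma_{i-1}|$. They contribute at most $3\sum_ik_{i-1}|\Gamma_{i-1}|$. This proves \eqref{eq:cost}. It also shows that all these arcs have length at most $\frac12$ if $k_0$ is large.

\emph{Step 3: the depths.} Define
\[
h(\zeta)=\max_{I\in\calI_i}\frac{|I|^3}{(|I|+\dist(\zeta,I))^2},\qquad h_a=\max\{d_a,h(x_a)\}.
\]
Let $r=|\xi-\zeta|$. Using at $\zeta$ the arc that realizes $h(\xi)$, we find $h(\zeta)\ge h(\xi)(1+r/h(\xi))^{-2}$. It follows that $h(\xi)\le4h(\zeta)$ when $r\le h(\xi)$, and that in all cases
\begin{equation}\label{eq:tails}
h(\xi)\le4h(\zeta)^{1/3}\bigl(h(\zeta)+r\bigr)^{2/3},\qquad h(\zeta)+r\le4\bigl(h(\xi)+r\bigr).
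\end{equation}
On each $I\in\calI_i$ we have $h\ge|I|$, so $h$ varies there by a factor of at most $4$. The parent of $I$ is not heavy, and $h_a\le\max\{d_a,|I|\}\,h(x_a)/|I|$ for $x_a\in I$. Therefore
\[
\sum_{a\in Z_i,\ x_a\in I}h_a\lesssim\Lambda\int_Ih\,|d\xi| .
\]
Since $\int_\T h\,|d\xi|\lesssim\sum_{I\in\calI_i}|I|^2$, the first assertion follows from \eqref{eq:cost}. For $x_a,\xi\in I$ we have $|\zeta-b_a|\gtrsim|\zeta-\xi|+h(\xi)$. Hence, by \eqref{eq:tails},
\[
\sum_{a\in Z_i}\frac{h_a}{|\zeta-b_a|^2}\lesssim\Lambda\int_\T\frac{h(\xi)\,|d\xi|}{(|\zeta-\xi|+h(\xi))^2}\lesssim\Lambda\int_\T\frac{h(\zeta)^{1/3}\,|d\xi|}{(|\zeta-\xi|+h(\zeta))^{4/3}}\lesssim\Lambda .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:model}
For $0\le i\le p$ there are finite Blaschke products $B_i$ with zeros in $\{|z|\ge\frac12\}$, rational functions $R_i$, and sets $V_i\subset\T$ with the following properties, where $R=\prod_iR_i$.
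\begin{enumerate}
\item[(i)] $R_i$ is obtained from $B_i$ by replacing each factor $\beta_b$ by a convex combination of $1$ and $\beta_b$. Moreover $|B_i'|\le CL_i$ on $\T$.
\item[(ii)] $R$ vanishes on $Z'$, and $R(0)\ge c>0$.
\item[(iii)] $|R|\le e^{-5k_j}$ at all points of $\T$ within $2Y_j$ of $V_j$.
\item[(iv)] If $\zeta\in\T\setminus V_j$, then the zeros of the products $B_i$ with $i>j$ are at distance at least $Y_j/4$ from $\zeta$, and $\sum_{i>j}|B_i'(\zeta)|\le CL_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\pi_i\xi$ be a nearest point of $\Gamma_i$ to $\xi$. For $j=p,p-1,\dots,0$ define in turn
\begin{align*}
\mu_j&=\sum_{j<i\le p}\Bigl(\sum_{a\in Z_i}h_a\delta_{x_a}+\sum_{\xi\in X_i}k_iY_i\,\delta_{\pi_i\xi}\Bigr),\\
V_j&=\{\zeta\in\T:\dist(\zeta,\Gamma_j)\le Y_j\ \text{ or }\ K_{\mu_j}(\zeta)>L_j\},
\end{align*}
and let $X_j$ be a maximal $Y_j$-separated subset of $V_j$. The measure $\mu_j$ is carried by $\Gamma_j$, so
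\begin{equation}\label{eq:harnack}
K_{\mu_j}(\zeta)\ge\tfrac14K_{\mu_j}(\xi)\quad\text{if }|\zeta-\xi|\le\dist(\xi,\Gamma_j).
\end{equation}
For $\xi\in X_j$, the arc $I(\xi,Y_j/2)$ therefore lies either in the $2Y_j$-neighborhood of $\Gamma_j$ or in $\{K_{\mu_j}>L_j/4\}$. These arcs do not overlap. With (b), this gives
\[
Y_j\,\#X_j\lesssim|\Gamma_j|+\calE(\mu_j,L_j).
\]
Put $S=\sum_jk_jY_j\,\#X_j$. Apply \eqref{eq:adm} with $\nu_k=\mu_j$ for $k_{j-1}<k\le k_j$, where $k_{-1}=0$. There are at least $k_j/2$ such levels $k$, and $N_k\le L_j$ for each of them. Since $\|\mu_0\|\le C+S$, we obtain $S\le C(1+S)^\sigma$. As $S$ is finite and $\sigma<1$, we conclude that $S\le C$.

For points $a\in\overline\D$ and $b\in\D$ on the same radius, with $0<|b|\le|a|$, set
\[
\phi_{a,b}(z)=\frac{1+|b|}{1+|a|}\cdot\frac{|a|-\bar x_az}{1-\bar bz}=\lambda+(1-\lambda)\beta_b(z),\qquad\lambda=\frac{|a|-|b|}{(1+|a|)(1-|b|)}\in[0,\tfrac12].
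\]
Consider the pairs $(a,b_a)$ with $a\in Z_i$, together with the pairs $(\xi,(1-Y_i)\xi)$ with $\xi\in X_i$, each of the latter repeated $k_i$ times. Taking products over this list, let
\[
B_i=\prod\beta_b^{150},\qquad R_i=\prod\phi_{a,b}^{150}.
\]

Property (i) follows from Lemma~\ref{lem:push} and the separation of $X_i$, since $k_i/Y_i=QL_i$. For (ii), note that $\phi_{a,b}(a)=0$ and $\phi_{a,b}(0)\ge|b|\ge e^{-2d_b}$, and that the sum of all the $d_b$ is at most $C+S$.

For (iii), let $\zeta$ be within $2Y_j$ of $V_j$. Then $r=|\zeta-\xi|\le3Y_j\le1$ for some $\xi\in X_j$. With $b=(1-Y_j)\xi$,
\[
1-|\phi_{\xi,b}(\zeta)|^2=\frac{Y_j^2(1-r^2/4)}{Y_j^2+|b|r^2}\ge\frac3{40}.
\]
So $|\phi_{\xi,b}(\zeta)|\le e^{-1/30}$. This factor occurs $150k_j$ times, and all other factors are bounded by $1$.

For (iv), let $\zeta\notin V_j$ and $i>j$. Each point $b$ in the list for $B_i$ corresponds to a mass $d_b$ of $\mu_j$ placed at some $t\in\Gamma_j$. It suffices to show that $|\zeta-t|\le4|\zeta-b|$, because $|\zeta-t|>Y_j$ and $K_{\mu_j}(\zeta)\le L_j$. For $b=b_a$ this is \eqref{eq:factor}. Let $b=(1-Y_i)\xi$ and $t=\pi_i\xi$. If $|\xi-t|>Y_i$ and $|\xi-t|\ge|\zeta-\xi|$, then \eqref{eq:harnack} would give
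\[
K_{\mu_j}(\zeta)\ge K_{\mu_i}(\zeta)\ge\tfrac14K_{\mu_i}(\xi)>L_i/4\ge L_j,
\]
which is false. Hence $|\xi-t|\le\max\{Y_i,|\zeta-\xi|\}\le2|\zeta-b|$, and so $|\zeta-t|\le4|\zeta-b|$.
\end{proof}

\section{Removing the poles}\label{sec:poles}

We use H\"ormander's theorem \cite[Theorem~4.4.2]{Hor90} in the following form. If $\varphi$ is subharmonic in $\C$ and the right-hand side below is finite, then $\bar\partial g=w$ has a solution with
\begin{equation}\label{eq:hormander}
\int_\C|g|^2e^{-2\varphi}(1+|z|^2)^{-2}\,dA\le\int_\C|w|^2e^{-2\varphi}\,dA .
\end{equation}

\begin{lemma}\label{lem:kill}
Let $k,L\ge1$. Let $B$ be a finite Blaschke product with zeros in $\{|z|\ge\frac12\}$ and with $|B'|\le L$ on $\T$. Then there is a polynomial $\Psi$ of degree at most $CL$ such that $B\Psi$ is a polynomial, $\|\Psi-1\|\le CL^3$, and
\[
|\Psi(\zeta)-1|\le CL^3e^{-k}
\]
at every $\zeta\in\T$ whose distance from the zeros of $B$ is at least $k/L$. The constants are absolute.
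\end{lemma}

\begin{proof}
We may assume that $B$ is not constant. By \eqref{eq:angular}, $B$ has at most $L$ zeros, and each has $d_b\ge1/L$. Let $d(\zeta)$ be the distance from $\zeta\in\T$ to the zeros, and put $Y=k/L$. Choose a smooth function $\Theta:\T\to[0,k]$ that vanishes where $d\le Y/2$, equals $k$ where $d\ge Y$, and satisfies $|\Theta'|\lesssim L$ and $|\Theta''|\lesssim L/Y$. Then $\Theta\le2Ld$. Extend $\Theta$ harmonically to $\D$. Its normal derivative on $\T$ is $\lesssim Y\|\Theta''\|+\|\Theta\|/Y\lesssim L$, so $|\nabla\Theta|\lesssim L$ in $\overline\D$.

For a large absolute constant $A$ define
\[
\varphi(z)=\begin{cases}-\Theta(z),&|z|\le1,\\-\Theta(1/\bar z)-\log|B(z)|+AL\log|z|,&|z|\ge1.\end{cases}
\]
This function is continuous across $\T$ and subharmonic off $\T$. Its radial derivative jumps by $AL-|B'|+2\partial_r\Theta\ge0$ across $\T$. Hence $\varphi$ is subharmonic in $\C$.

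For each pole $q=1/\bar b$ put $\rho_q=|q|-1\in[1/L,1]$. Let $\chi=\prod_q\chi_0(|z-q|/\rho_q)$, where $0\le\chi_0\le1$ is smooth, vanishes on $[0,\frac14]$ and equals $1$ on $[\frac12,\infty)$. Then $|\bar\partial\chi|\lesssim L^2$, and $\chi=1$ for $|z|\le1+1/(2L)$.

Let $z$ be in the support of $\bar\partial\chi$, and put $\zeta=z/|z|$ and $t=|z|-1\le\frac32$. For every pole we have $|z-q|\ge\rho_q/4$ and $|z-q|\ge t-\rho_q$. So $|z-q|\gtrsim t$, and therefore $|z-q|\gtrsim|\zeta-q|$. By \eqref{eq:outside}, $\log|B(z)|\lesssim Lt$. For some pole we have $|z-q|\le\rho_q/2$. This gives $d(\zeta)\lesssim t$, and so $\Theta(1/\bar z)\lesssim Lt$. Thus $\varphi(z)\ge0$ if $A$ is large.

Solve $\bar\partial g=\bar\partial\chi$ with \eqref{eq:hormander}, whose right-hand side is $\lesssim L^4$. The function $\Psi=\chi-g$ is entire. Since $\varphi\le AL\log^+|z|$, it is a polynomial of degree at most $AL+1$. Near a pole $q$ of order $m$ we have $\Psi=-g$ and $e^{-2\varphi}\asymp|z-q|^{-2m}$. Hence $\Psi$ vanishes at $q$ to order at least $m$, and $B\Psi$ is a polynomial.

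Finally, let $\zeta\in\T$. On the disk $|z-\zeta|\le1/(2L)$ the function $g=1-\Psi$ is holomorphic and $\varphi\le-\Theta(\zeta)+C$. The mean value inequality gives $|1-\Psi(\zeta)|\lesssim L^3e^{-\Theta(\zeta)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:suff}]
\emph{Step 1: the polynomial.} For $1\le i\le p$ apply Lemma~\ref{lem:kill} to $B_i$, with $k=5k_{i-1}$ and $L=C_*L_i$. Here $C_*$ is a fixed constant, so large that $|B_i'|\le L$ and $k/L\le Y_{i-1}/4$. We obtain polynomials $\Psi_i$ of degree $\lesssim L_i$ such that $R_i\Psi_i$ is also a polynomial of degree $\lesssim L_i$. Recall that $\log L_i=o(k_{i-1})$. By Proposition~\ref{prop:model}(iv), there is an index $i_0$, independent of $Z'$ and $p$, such that for $i>i_0$
\[
1+\|\Psi_i-1\|\le e^{k_{i-1}/2},\qquad|\Psi_i-1|\le e^{-9k_{i-1}/2}\quad\text{on }\T\setminus V_{i-1}.
\]
We may assume $p>i_0$. For $i_0\le j\le p$ put
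\[
f_j=R\prod_{i_0<i\le j}\Psi_i .
\]
The product of the $\Psi_i$ here has norm at most $e^{k_j/2}$. We use Proposition~\ref{prop:model}(iii) on $V_j$, and the bound for $\Psi_{j+1}-1$ off $V_j$. This gives $\|f_{j+1}-f_j\|\le e^{-4k_j}$, and hence
\begin{equation}\label{eq:cauchy}
\|f_p-f_j\|\le2e^{-4k_j}.
\end{equation}
Since $f_{i_0}=R$, we can take $i_0$ so large that $|f_p(0)|\ge c/2$, with $c$ from Proposition~\ref{prop:model}(ii).

Let $P_0=\prod(1-\bar bz)$, the product being over the zeros of $B_0,\dots,B_{i_0}$. Its degree and its norm are bounded by a constant, and $P_0(0)=1$. Thus $f=P_0f_p$ is a polynomial of degree $\lesssim L_p$ that vanishes on $Z'$ and satisfies $\|f\|\le C$ and $|f(0)|\ge c/2$.

\emph{Step 2: the coefficients.} We claim that
\begin{equation}\label{eq:level}
|\hat f(m)|\le Ce^{-4k_j}\qquad(j\ge i_0,\ m\ge C_2L_j).
\end{equation}
For $j\ge p$ this follows from the degree of $f$. For $j<p$, by \eqref{eq:cauchy} it is enough to prove the estimate for $g=P_0f_j$.

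Write $g=F\prod_{i>j}R_i$. The factor $F$ is a polynomial of degree $\lesssim L_j$ with $\|F\|\le Ce^{k_j/2}$. Let $\zeta\in\T\setminus V_j$ and $|z-\zeta|\le Y_j/8$. By Proposition~\ref{prop:model}(iv), $|1-\bar bz|\ge\frac12|\zeta-b|$ for all zeros of the $B_i$ with $i>j$. So $g$ is holomorphic on this disk. By \eqref{eq:outside} and $L_jY_j\le k_j$, it satisfies $|g(z)|\le e^{Ck_j}$ there. On the other hand, $|g|\le Ce^{-4k_j}$ at the points of $\T$ within $2Y_j$ of $V_j$.

Choose $\tau:\T\to[0,1]$ that vanishes within $Y_j$ of $V_j$, equals $1$ at distance more than $2Y_j$ from $V_j$, and has angular derivatives
\[
|\tau^{(l)}|\le(Ck_j/Y_j)^l\qquad(l\le k_j).
\]
Such a function is obtained by convolving an indicator function with $k_j+1$ normalized indicators of arcs of length $Y_j/(10k_j)$. The Cauchy estimates and the Leibniz rule give
\[
\|(\tau g)^{(k_j)}\|\le e^{Ck_j}(Ck_j/Y_j)^{k_j}\le(C'L_j)^{k_j}.
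\]
Therefore the $m$th Fourier coefficient of $\tau g$ is at most $e^{-4k_j}$ for $m\ge e^4C'L_j$. Since $\|(1-\tau)g\|\le Ce^{-4k_j}$, \eqref{eq:level} follows.

Now let $k_j\le k<k_{j+1}$ with $j\ge i_0$. In the first case of \eqref{eq:dichotomy} we use \eqref{eq:level} for $j$, and in the second case for $j+1$. In both cases $|\hat f(m)|\le Ce^{-2k}$ for $m\ge4eC_2N_k$. Consequently
\begin{equation}\label{eq:final}
|\hat f(m)|\le C\,T(m/C)^{-2}\qquad(m\ge0).
\end{equation}

\emph{Step 3: the limit.} Let $Z'$ increase through all terms of $Z$ that were not set aside. By \eqref{eq:final}, a subsequence of the polynomials $f$ converges on $\overline\D$ with all derivatives. The limit satisfies \eqref{eq:final}, vanishes on those terms, and is nonzero at the origin. Multiply it by a polynomial that vanishes on the terms set aside. If $Z\subset\D$, divide also by the unwanted part of the inner factor. By Lemma~\ref{lem:coeff}, the result lies in $A\{M\}$.
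\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{remark}
Let $Z=(1,1,\dots)$. If $Z$ is a zero set, Lemma~\ref{lem:kernel} with $\nu_k=\delta_1$ gives $\sum N_k^{-1/2}<\infty$. Conversely, if this series converges, then $kN_k^{-1/2}$ is bounded, and the arcs $G_k=I(1,N_k^{-1/2})$ are admissible by \eqref{eq:onearc}. We recover the Salinas--Korenblum condition $\int_1^\infty r^{-3/2}\log T(r)\,dr<\infty$.
\end{remark}

\section{Derivatives of Blaschke products}\label{sec:blaschke}

In this section we assume \eqref{eq:regular} and write $\omega=\log T$. Taking $r=N_k$ and $t=N_l/N_k$ in \eqref{eq:regular}, we get $N_l\gtrsim(l/k)^{1/\sigma}N_k$ for $l\ge k$. It follows that $k/N_k\to0$ and
\begin{equation}\label{eq:reg2}
\frac l{N_l}\lesssim\frac k{N_k}\quad(l\ge k),\qquad\sum_{l\ge k}\frac1{N_l}\lesssim\frac k{N_k},\qquad\sum_{k\ge1}\min\Bigl\{1,\frac r{N_k}\Bigr\}\lesssim1+\omega(r).
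\end{equation}
For the last estimate, split the sum at $k=\lfloor\omega(r)\rfloor+1$. We abbreviate $x_{a_j}$ and $d_{a_j}$ to $x_j$ and $d_j$.

\begin{proof}[Proof of necessity in Theorem~\ref{thm:blaschke}]
Let $(G_k)$ be given by Theorem~\ref{thm:main}, and let $B$ have zeros $b_j=(1-h_j)x_j$. Let $\kappa_j\le\infty$ be the first $k$ with $x_j\notin G_k$, and put $\nu_k=\sum_{\kappa_j>k}h_j\delta_{x_j}$. By \eqref{eq:factor} and \eqref{eq:angular},
\[
|B'|\le8K_{\nu_k}+\sum_{\kappa_j\le k}|\beta_{b_j}'|\quad\text{on }\T .
\]
Each $|\beta_b'|$ has integral $2\pi$, and $\omega(r)\le1+\sum_k\min\{1,r/N_k\}$. Lemma~\ref{lem:kernel} and \eqref{eq:reg2} therefore give
\[
\int_\T\omega(|B'|)\,|d\zeta|\lesssim1+\sum_k\calE(\nu_k,N_k)+\sum_j\sum_{k\ge\kappa_j}\frac1{N_k}\le C+C\sum_{\kappa_j<\infty}y_{\kappa_j}.
\]
The terms with $y_{\kappa_j}\le4d_j$ have a finite sum.

Among the other indices, let $F(\zeta)$ count those with $|\zeta-x_j|\le y_{\kappa_j}/4$. It remains to show that $F$ is integrable. If $F(\zeta)>0$, choose a counted index $j^*$ for which $y_{\kappa_j}$ is largest, and put $k=\kappa_{j^*}$. All the counted points $a_j$ lie within $y_k$ of $x_{j^*}$, and $x_{j^*}\notin G_k$. So $F(\zeta)\le k-1$ by (a). For each $l<k$ we have $x_{j^*}\in G_l$, and thus $\dist(\zeta,G_l)\le y_k\le Cy_l$. Hence
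\[
F(\zeta)\le\#\{l:\dist(\zeta,G_l)\le Cy_l\}.
\]
By (b), the integral of the right-hand side is $\lesssim\sum_l|G_l|<\infty$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:blaschke}]
Choose $Q\ge1$ so that all $y_k\le\frac12$, and put $\rho_k=\max_{l\ge k}y_l$. This sequence is nonincreasing, and $\rho_k\asymp k/N_k$ by \eqref{eq:reg2}. The sets
\[
E_k=\{\xi\in\T:n_Z(\xi,\rho_k)\ge k\},\qquad G_k=\{\zeta\in\T:\dist(\zeta,E_k)\le\rho_k\}
\]
decrease, and $(G_k)$ satisfies (a) and (b). We show that it is admissible.

By a \emph{family} we mean a countable collection of triples $(c_i,l_i,\xi_i)$ with $c_i>0$, $\xi_i\in E_{l_i}$, and finite mass $\sum c_i$. Given a family, put $z_i=(1-\rho_{l_i})\xi_i$ and
\[
\Phi_k(\zeta)=\sum_{l_i\ge k}\frac{c_i}{|\zeta-z_i|^2},\qquad W(\zeta)=\sum_k\min\Bigl\{1,\frac{\Phi_k(\zeta)}{N_k}\Bigr\}.
\]

\emph{Step 1: $W$ is integrable.} We may assume that $\sum c_i\le1$. Choose $t_{ij}\ge0$, not exceeding the contribution of $a_j$ to $n_Z(\xi_i,\rho_{l_i})$, with $\sum_jt_{ij}=l_i$. Put $h_j=\sum_ic_it_{ij}/l_i$, so that $\sum h_j\le1$. Let $B$ be the Blaschke product with zeros $b_j=(1-\max\{d_j,h_j\})x_j$, and let $B_Z$ be the one with zeros $Z$. Both satisfy \eqref{eq:Bcond}. The function $F(\zeta)=\#\{j:|\zeta-a_j|\le h_j\}$ is integrable.

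Fix $\zeta$ and $i$. The indices $j$ with $|\zeta-a_j|\le h_j$ have total weight $\sum t_{ij}\le F(\zeta)$. If $|\zeta-a_j|>4|\zeta-z_i|$, then $|\xi_i-a_j|\ge\frac12|\zeta-a_j|>\rho_{l_i}$. These indices have total weight at most
\[
4\rho_{l_i}|B_Z'(\zeta)|\le C_3\,l_i|B_Z'(\zeta)|/N_{l_i}.
\]
Suppose that
\[
l_i>\kappa(\zeta):=4F(\zeta)+\omega\bigl(4C_3|B_Z'(\zeta)|\bigr).
\]
Then each of the two groups has weight at most $l_i/4$. The remaining indices have weight at least $l_i/2$ and satisfy $|\zeta-b_j|\le2|\zeta-a_j|\le8|\zeta-z_i|$. Consequently, for $k>\kappa(\zeta)$,
\[
|B'(\zeta)|\ge\sum_i\frac{c_i}{l_i}\sum_j\frac{t_{ij}}{|\zeta-b_j|^2}\ge\frac{\Phi_k(\zeta)}{128}.
\]
By \eqref{eq:reg2}, $W\le\kappa+C(1+\omega(|B'|))$. This is integrable by \eqref{eq:regular} and \eqref{eq:Bcond}.

\emph{Step 2: a uniform bound.} We claim that every family satisfies
\begin{equation}\label{eq:W}
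\int_\T W\,|d\zeta|\le C\Bigl(1+\sum_ic_i\Bigr)^\sigma .
\end{equation}
The integrals are bounded over families of mass at most $1$. Otherwise we could take such families with integrals at least $4^n$, multiply their masses by $2^{-n}$, and combine them into a family that violates Step~1.

Now multiply all masses by $t\ge1$. At a point where $W(\zeta)<\infty$, let $k$ be the first index with $\Phi_k(\zeta)<N_k$. Then $k\le1+W(\zeta)$, and $\Phi_l(\zeta)<N_k$ for all $l\ge k$. By \eqref{eq:reg2} and \eqref{eq:regular}, the new value of $W(\zeta)$ is at most
\[
k+\sum_l\min\{1,tN_k/N_l\}\lesssim k+\omega(tN_k)\lesssim t^\sigma(1+W(\zeta)).
\]
This proves \eqref{eq:W}.

\emph{Step 3: $\sum|G_k|<\infty$.} For each $k\in\{1,2,4,\dots,2^n\}$ take a maximal $\rho_k$-separated subset of $E_k$, and give its points mass $k\rho_k$ and level $k$. The total mass of this family is $\lesssim S:=\sum_{m\le n}2^m|G_{2^m}|$. For these $k$ we have $\Phi_l\gtrsim k/\rho_k\gtrsim N_l$ on $G_k$ whenever $l\le k$. So $W\gtrsim k$ on $G_k$, and therefore $\int_\T W\,|d\zeta|\gtrsim S$. By \eqref{eq:W}, $S$ is bounded independently of $n$. Since the sets $G_k$ decrease, the claim follows.

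\emph{Step 4: the estimate \eqref{eq:adm}.} Let $\nu_1\ge\dots\ge\nu_n$ be as in \eqref{eq:adm}, and put $\nu_{n+1}=0$. Replace each atom $c\delta_t$ of $\nu_l-\nu_{l+1}$ by a triple $(c,l,\xi)$ with $\xi\in E_l$ and $|\xi-t|\le2\rho_l$. The resulting family has mass $\|\nu_1\|$. If $\dist(\zeta,G_k)\ge\rho_k$, then $K_{\nu_k}(\zeta)\le16\Phi_k(\zeta)$. The other points $\zeta$ form a set of length $\lesssim|G_k|$. Hence
\[
\sum_k\calE(\nu_k,N_k)\lesssim\sum_k|G_k|+\int_\T W\,|d\zeta|\lesssim(1+\|\nu_1\|)^\sigma .
\]
Thus $(G_k)$ is admissible, and Proposition~\ref{prop:suff} finishes the proof.
\end{proof}

\begin{remark}
Let $M_n=n!^{1/s}$, and let $E$ be the set of cluster points of a zero set. Then $E\subset\bigcap_kG_k$. Lemma~\ref{lem:kernel} with $\nu_k=\nu$ shows that $|S_\nu'|=2K_\nu$ lies in $L^s(\T)$ for every measure $\nu$ on $E$. In particular, no Gevrey zero set clusters at every point of the Cantor set of \cite[Section~3]{FH26}, although that set satisfies \eqref{eq:theta}.
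\end{remark}

\begin{thebibliography}{99}
\bibitem{AC74} P.~R. Ahern and D.~N. Clark, \emph{On inner functions with $H^p$ derivative}, Michigan Math. J. \textbf{21} (1974), 115--127.

\bibitem{Beu40} A.~Beurling, \emph{Ensembles exceptionnels}, Acta Math. \textbf{72} (1940), 1--13.

\bibitem{BM62} A.~Beurling and P.~Malliavin, \emph{On Fourier transforms of measures with compact support}, Acta Math. \textbf{107} (1962), 291--309.

\bibitem{BFV} A.~Borichev, R.~Frank and A.~Volberg, \emph{Counting eigenvalues of Schr\"odinger operator with complex fast decreasing potential}, arXiv:1811.05591.

\bibitem{Car52} L.~Carleson, \emph{Sets of uniqueness for functions regular in the unit circle}, Acta Math. \textbf{87} (1952), 325--345.

\bibitem{EG05} I.~Egorova and L.~Golinskii, \emph{On limit sets for the discrete spectrum of complex Jacobi matrices}, arXiv:math/0502544.

\bibitem{FH26} P.~C. Fang and Y.~He, \emph{Beurling--Carleson endpoint counterexamples: singular inner functions and a semilinear equation}, arXiv:2608.08715.

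\bibitem{Hor90} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, Amsterdam, 1990.

\bibitem{Hru77} S.~V. Hru\v s\v c\"ev, \emph{Sets of uniqueness for the Gevrey classes}, Ark. Mat. \textbf{15} (1977), 253--304.

\bibitem{IN24} O.~Ivrii and A.~Nicolau, \emph{Beurling--Carleson sets, inner functions and a semilinear equation}, Anal. PDE \textbf{17} (2024), no.~7, 2585--2618.

\bibitem{Kor65} B.~I. Korenblum, \emph{Quasianalytic classes of functions in a circle}, Dokl. Akad. Nauk SSSR \textbf{164} (1965), 36--39.

\bibitem{KP74} V.~S. Korolevich and E.~A. Pogorelyi, \emph{On the zeros of analytic functions belonging to Gevrey classes}, Math. Notes \textbf{15} (1974), 514--517.

\bibitem{MNH06} J.~Mashreghi, F.~L. Nazarov and V.~P. Havin, \emph{Beurling--Malliavin multiplier theorem: the seventh proof}, St. Petersburg Math. J. \textbf{17} (2006), 699--744.

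\bibitem{Nel71} J.~D. Nelson, \emph{A characterization of zero sets for $A^\infty$}, Michigan Math. J. \textbf{18} (1971), 141--147.

\bibitem{Sal55} B.~Rodr\'iguez-Salinas, \emph{Funciones con momentos nulos}, Rev. Acad. Ci. Madrid \textbf{49} (1955), 331--368.

\bibitem{Sod19} S.~Sodin, \emph{On the number of zeros of functions in analytic quasianalytic classes}, arXiv:1902.05016.

\bibitem{TW71} B.~A. Taylor and D.~L. Williams, \emph{Zeros of Lipschitz functions analytic in the unit disc}, Michigan Math. J. \textbf{18} (1971), 129--139.
\end{thebibliography}
\end{document}
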